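\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{theorem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\theoremheaderfont{\normalfont\bfseries}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theorembodyfont{\upshape}
{\theoremstyle{break}
\newtheorem{remark}{Remark}
}
\newcommand{\qed}{\nopagebreak\par\hspace*{\fill}$\square$\par\vskip2mm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\gr}{gr}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\one}{\mathbf 1}

\title{Cohomology of finite dimensional Hopf algebras grows subexponentially in every characteristic}
\author{Claude}
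\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\sloppy

\begin{abstract}
Let $H$ be a finite dimensional Hopf algebra over a field $k$ of any characteristic.
We prove that $\dim H^m(H,k)\le \exp(Cm/\log m)$ for $m\ge2$, where $C$ depends only on $\dim H$.
The same bound holds for the Ext groups in any finite tensor category.
For cocommutative $H$ the Friedlander--Suslin theorem gives a polynomial bound, and the finite generation conjecture of Etingof and Ostrik predicts one in general. But in positive characteristic no general bound better than the trivial exponential one seems to have been known.
We do not prove the conjecture. We do obtain the predicted polynomial bound whenever the Poincar\'e series is rational, in particular for all Koszul Hopf algebras.
\end{abstract}

\section{Introduction}

All our results come from one inequality. It compares the cohomology in degree about $nr$ with the size of an $r$-th symmetric power of the $n$-th syzygy.

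\begin{theorem}\label{key}
Let $\B$ be a braided finite tensor category over an algebraically closed field, and let $d\ge2$ be an integer with $\FPdim\B\le d$.
Let $n\ge2$ be even and let $N$ be the length of the syzygy $\Omega^n\one$.
Then for every simple object $W$ and all integers $r\ge1$ and $t>rd$,
$$\dim\Ext^{nr+t}_\B(\one,W)\ \le\ \binom{N+r-1}{r}\,(32d^6)^t .$$
\end{theorem}

\begin{remark}
With $N^r$ in place of the binomial coefficient this is easy, because $(\Omega^n\one)^{\otimes r}$ is the sum of $\Omega^{nr}\one$ and a projective object.
What matters is that the binomial coefficient is at most $4^r$ once $r\ge N$, while the other factor does not involve $n$.
\end{remark}

\begin{theorem}[Subexponential growth]\label{main}
For every $d$ there is a constant $C$ with the following property.
Let $\C$ be a finite tensor category with $\FPdim\C\le d$, over an algebraically closed field of any characteristic.
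Then for all objects $X$, $Y$ and all $m\ge2$,
$$\dim\Ext^m_\C(X,Y)\ \le\ \FPdim(X)\,\FPdim(Y)\,\exp\Bigl(\frac{Cm}{\log m}\Bigr).$$
\end{theorem}

No braiding is assumed here. Three consequences follow.

\begin{corollary}\label{hopf}
Let $H$ be a finite dimensional Hopf algebra over any field and let $M$, $M'$ be finite dimensional $H$-modules.
Then $\dim\Ext_H^m(M,M')\le \dim M\,\dim M'\,\exp(Cm/\log m)$ for $m\ge2$, with $C$ depending only on $\dim H$.
The Hochschild cohomology of $H$ obeys a bound of the same form.
\end{corollary}

\begin{corollary}\label{series}
Let $X$, $Y$ be objects of a finite tensor category $\C$. Then either $\dim\Ext^m_\C(X,Y)$ is a quasi-polynomial in $m$ for large $m$, or the series $\sum_m\dim\Ext^m_\C(X,Y)z^m$ has the unit circle as natural boundary.
If $\C$ is equivalent, as an abelian category, to the modules over a Koszul algebra, then all its Ext groups grow at most polynomially.
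\end{corollary}

\begin{corollary}\label{base}
Let $R$ be a commutative noetherian ring of finite Krull dimension, and let $H$ be a Hopf algebra over $R$ that is finitely generated and projective as an $R$-module.
Then the trivial module $R$ has a resolution by free $H$-modules whose $m$-th term has rank $\exp(O(m/\log m))$.
\end{corollary}

\begin{remark}
Finite generation of cohomology implies polynomial growth, cf.\ \cite[Section~4]{BPW}. It holds for finite groups \cite{Evens}, for finite group schemes over a field \cite{FS}, and for finite flat group schemes over a noetherian ring \cite{vdK}.
Friedlander and Suslin raised the question for arbitrary finite dimensional Hopf algebras, and \cite[Conjecture~2.18]{EO} extends it to finite tensor categories. See \cite{Bergh} for a recent account.
\end{remark}

\begin{remark}
Finite generation has also been proved for several families of Hopf algebras, among them small quantum groups \cite{GK}, finite supergroup schemes \cite{Drupieski}, Drinfeld doubles of finite group schemes \cite{Negron}, and many pointed Hopf algebras \cite{AAPW}.
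For these the known results are stronger than Theorem~\ref{main}. Their proofs use the structure of the family at hand.
For symmetric categories in positive characteristic a structure theory is now available \cite{CF}. For general finite tensor categories there is none, and we use none.
\end{remark}

\begin{remark}
The tensor structure cannot be dropped. Over a commutative artinian Gorenstein local algebra that is not a complete intersection, the Betti numbers of the residue field grow exponentially \cite[Section~8]{Avramov}.
\end{remark}

\section{Discussion}

We fall short of finite generation, and in general also of a polynomial bound. What we exclude is exponential growth, for all finite tensor categories at once. The main interest lies in positive characteristic.

In a symmetric category of characteristic zero one would prove Theorem~\ref{key} by passing from $(\Omega^n\one)^{\otimes r}$ to its symmetric part. In our situation there are two obstacles. The group that acts on the tensor power is the braid group, not the symmetric group $\Sigma_r$. And even if $\Sigma_r$ did act, taking coinvariants would not be exact.

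For the first obstacle we let $\Sigma_r$ permute the variables of functors $\B^r\to\B$, and we resolve the trivial functor by functors made from the $r$-fold tensor product. We need to know that the tensor product is isomorphic to each of its permutations, but we need no coherence between these isomorphisms.
The second obstacle costs one step in this resolution for each layer in a filtration of the $r$-th power of $\Omega^n\one$. Since Loewy lengths in $\B$ are bounded, the number of layers is linear in $r$ and independent of $n$. This is the source of the condition $t>rd$.

Several ingredients are borrowed. Playing $r!$ against an exponential goes back to Regev \cite{Regev} and is central in Deligne's work \cite{Deligne}. Equivariant tensor powers of a resolution occur in the Steenrod and Evens constructions. Lemma~\ref{ghost} is a numerical form of Kelly's ghost lemma \cite{Kelly}. Relative resolutions of a similar kind are used for Davydov--Yetter cohomology \cite{FGS}, and passing to the Drinfeld center in questions of finite generation is taken from \cite{NP}. We also use a lemma of Wall \cite{Wall} and the resolutions of De Concini and Salvetti \cite{DS}.

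\section{Conventions}

Except in Corollaries \ref{hopf} and \ref{base}, the ground field $k$ is algebraically closed. Finite tensor categories are as in \cite{EO}, \cite{EGNO}. We write $|X|$ for the Frobenius--Perron dimension of $X$, and $P(S)$ for the projective cover of a simple object $S$. Thus $\FPdim\C=\sum_S|S|\,|P(S)|$. We use the following facts from \cite[Chapters 4, 6, 7]{EGNO}.
\begin{itemize}
\item The tensor product is exact in each variable, and a tensor product with a projective factor is projective.
\item The function $|\cdot|$ is additive on short exact sequences and multiplicative on tensor products. One has $|X^*|=|X|$, and the length of $X$ is at most $|X|$.
\item The Drinfeld center of $\C$ is a braided finite tensor category of dimension $(\FPdim\C)^2$. The forgetful functor to $\C$ is exact, preserves $|\cdot|$, and takes projectives to projectives.
\end{itemize}

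Syzygies are taken in minimal projective resolutions. Suppose $\FPdim\C\le d$. Then $\sum_S|P(S)|\le d$. So $|S|\le d$ for simple $S$, and every object has Loewy length at most $d$. The projective cover of $X$ has dimension at most $d|X|$. Hence, for $W$ simple and $t\ge0$,
\begin{equation}\label{trivial}
|\Omega^tX|\le d^t|X|,\qquad \dim\Ext^t(X,W)\le d^t|X| .
\end{equation}

Differentials of complexes lower the degree. For a bounded complex $K$ we write $\Ext^m(K,W)$ for the space of maps $K\to W[m]$ in the derived category. Its dimension is at most $\sum_j\dim\Ext^{m-j}(K_j,W)$.
The symbol $\otimes$ without subscript is the tensor product of the category, and $\boxtimes$ is the external tensor product over $k$. Modules and bimodules over $k$-algebras are finite dimensional.

\section{Proofs}

\paragraph{Proof of Theorem~\ref{main} assuming Theorem~\ref{key}.}
Let $\B$ be the Drinfeld center of $\C$. After enlarging $d$ we may assume that $d\ge 2$ is an integer and $\FPdim\B\le d$.
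Let $m$ be large in terms of $d$. Take for $n$ the largest even integer with $d^n\le\sqrt m$, and put
$$r=\Bigl\lfloor\frac{m-1}{n+d}\Bigr\rfloor,\qquad t=m-nr .$$
Then $rd<t\le rd+n+d$. By (\ref{trivial}) the length $N$ of $\Omega^n\one$ in $\B$ is at most $\sqrt m$. As $m$ is large, we have $r\ge\sqrt m\ge N$ and $r\ge n+d$. So Theorem~\ref{key} yields
$$\dim\Ext^m_\B(\one,W)\le 4^r(32d^6)^{(d+1)r}$$
for every simple $W$. Moreover $r\le m/n$ and $n\ge \log m/(2\log d)-2$. The remaining finitely many $m\ge2$ are covered by (\ref{trivial}).

In the minimal projective resolution $P_\bullet$ of $\one$ in $\B$, the object $P(W)$ occurs in $P_m$ with multiplicity $\dim\Ext^m_\B(\one,W)$. Therefore $|P_m|\le\exp(Cm/\log m)$ for $m\ge2$, with $C$ depending only on $d$.
Now view $P_\bullet$ in $\C$. Then $P_\bullet\otimes X$ is a projective resolution of $X$, and
$$\dim\Ext^m_\C(X,Y)\le\dim\Hom_\C(P_m\otimes X,Y)\le|P_m|\,|X|\,|Y| .$$
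\qed

\paragraph{Proof of Corollary~\ref{hopf}.}
Extend scalars to the algebraic closure. For $H$-modules the Frobenius--Perron dimension is the usual dimension, and the module category has dimension $\dim H$. Hochschild cohomology equals $\Ext^*_H(k,H)$, with the adjoint action on $H$.
\qed

\paragraph{Proof of Corollary~\ref{series}.}
The series has integer coefficients, and by Theorem~\ref{main} it converges in the open unit disc. By the P\'olya--Carlson theorem \cite{Carlson}, such a series either has the unit circle as natural boundary, or is a rational function whose poles are roots of unity. In the second case its coefficients are eventually quasi-polynomial.

For a finite dimensional Koszul algebra, the matrix of Poincar\'e series of pairs of simple modules is, up to transposition, the inverse of the matrix of Hilbert series evaluated at $-z$ \cite[Section~2.11]{BGS}. So these series are rational, and their coefficients grow at most polynomially. For arbitrary $X$, $Y$ use composition series.
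\qed

\paragraph{Proof of Corollary~\ref{base}.}
The fibers $H_\kappa$ over the residue fields $\kappa$ of $R$ have bounded dimension. By Corollary~\ref{hopf} there are integers $b_m=\exp(O(m/\log m))$ with $\dim\Omega^m_{H_\kappa}(\kappa)\le b_m$ for all $\kappa$.

Start with $K_0=R$ and $g_0=1$. Given a surjection $H^{g_m}\to K_m$, let $K_{m+1}$ be its kernel. All $K_m$ are projective over $R$, so the construction commutes with passing to a fiber. Hence $K_{m+1}\otimes_R\kappa$ is the sum of $\Omega^{m+1}_{H_\kappa}(\kappa)$ and a projective module. As $H_\kappa$ is self-injective, that projective module is a summand of $H_\kappa^{g_m}$. By Nakayama's lemma $K_{m+1}$ is locally generated by $b_{m+1}+g_m$ elements.

A theorem of Swan \cite{Swan} says that a finitely generated module over a finite $R$-algebra that is locally generated by $g$ elements is generated by $g+\dim R$ elements. So we may take $g_{m+1}=b_{m+1}+g_m+\dim R$.
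\qed

We turn to Theorem~\ref{key}. From now on $\B$, $d$ and $r$ are as in that theorem.

\paragraph{Standard resolutions.}
Identify the abelian category $\B$ with the category of left modules over a basic algebra $\Lambda$. Then $|\Lambda|\le d$, and $\one$ is the one dimensional module given by a character $\varepsilon$ of $\Lambda$.
Let $\Gamma$ be the $r$-th tensor power of $\Lambda$ over $k$. For a subgroup $G$ of $\Sigma_r$, let $\Gamma G$ be the skew group algebra for the action that permutes the factors.

For a $(\Lambda,\Gamma G)$-bimodule $F$ and a left $\Gamma G$-module $M$ we put
$$F(M)=F\otimes_{\Gamma G}M\in\B .$$
When $G$ is trivial, $F$ gives a multilinear functor $(X_1,\dots,X_r)\mapsto F(X_1\boxtimes\cdots\boxtimes X_r)$ that is right exact in each variable. By the Eilenberg--Watts theorem this identifies $(\Lambda,\Gamma)$-bimodules with such functors, and bimodule maps with natural transformations.

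For $Y\in\B$ let $A_Y$ be the $(\Lambda,\Gamma)$-bimodule that belongs to the functor
$$(X_1,\dots,X_r)\mapsto Y\otimes X_1\otimes\cdots\otimes X_r .$$
We call a $(\Lambda,\Gamma G)$-bimodule \emph{standard} if it is isomorphic to $A_Y^G=A_Y\otimes_\Gamma\Gamma G$ for some $Y$. Note that $A_Y^G\oplus A_{Y'}^G=A^G_{Y\oplus Y'}$ and that $A_Y^G(M)=A_Y(M|_\Gamma)$.
A complex of $(\Lambda,\Gamma G)$-bimodules is \emph{relatively exact} if it becomes exact under
$$\Hom_{\Lambda,\Gamma G}(A_Y^G,-)=\Hom_{\Lambda,\Gamma}(A_Y,-)$$
for every $Y$. This condition depends only on the underlying complex of $(\Lambda,\Gamma)$-bimodules.
A \emph{standard resolution} of $F$ is a relatively exact complex $\cdots\to\Psi_1\to\Psi_0\to F\to0$ with all $\Psi_j$ standard.

Send $F$ to the functor $\Hom_{\Lambda,\Gamma G}(-,F)$ on the additive category of standard bimodules. By Yoneda's lemma, standard resolutions of $F$ become the projective resolutions of this functor by representable functors. So the following two facts about projective resolutions are available.
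\begin{itemize}
\item (Comparison.) Any two standard resolutions of $F$ are homotopy equivalent.
\item (Wall's lemma \cite{Wall}, proved by iterating mapping cones.) If $\cdots\to F_1\to F_0\to F\to0$ is relatively exact and each $F_i$ has a standard resolution $\Psi_{i,\bullet}$, then $F$ has a standard resolution with $j$-th term $\bigoplus_{i\le j}\Psi_{i,j-i}$.
\end{itemize}

\begin{lemma}\label{standard}
\begin{enumerate}
\item If $F$ is standard, then $M\mapsto F(M)$ is exact.
\item Restriction to a subgroup of $G$ takes standard resolutions to standard resolutions. So does the induction functor $-\otimes_\Gamma\Gamma G$.
\end{enumerate}
\end{lemma}

\paragraph{Proof of Lemma}
Every simple $\Gamma$-module has the form $S_1\boxtimes\cdots\boxtimes S_r$. Resolve it by the external product of projective resolutions of the $S_i$. As $\otimes$ is exact, we find $\Tor_1^\Gamma(A_Y,S_1\boxtimes\cdots\boxtimes S_r)=0$. So $A_Y$ is projective over $\Gamma$, which proves (1).

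For $g\in\Sigma_r$ let $F^g$ be the twist of a $(\Lambda,\Gamma)$-bimodule $F$ by $g$. It corresponds to the functor with permuted variables. The braiding shows that $(A_Y)^g\cong A_Y$.
The restriction of $A_Y^G$ to a subgroup is a sum of bimodules induced from twists of $A_Y$, so it is standard. Restriction does not affect relative exactness.
Induction takes $A_Y$ to $A_Y^G$. As a $(\Lambda,\Gamma)$-bimodule, $F\otimes_\Gamma\Gamma G$ is the sum of the $F^g$, and
$$\Hom(A_Y,F^g)\cong\Hom((A_Y)^{g^{-1}},F)\cong\Hom(A_Y,F)$$
naturally in $F$. So induction preserves relative exactness.
\qed

Let $T$ be the one dimensional bimodule on which $\Lambda$ and each factor of $\Gamma$ act through $\varepsilon$, and on which $G$ acts trivially. We use the same letter for all $r$ and $G$.
A \emph{Young subgroup} of $\Sigma_r$ is a subgroup $\Sigma_{\alpha_1}\times\cdots\times\Sigma_{\alpha_s}$ with $\alpha_1+\cdots+\alpha_s=r$.

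\begin{lemma}\label{small}
Let $G$ be a Young subgroup of $\Sigma_r$. The $(\Lambda,\Gamma G)$-bimodule $T$ has a standard resolution with terms $A^G_{Y_j}$, where $|Y_j|\le(4d^2)^{r+j}$.
\end{lemma}

\paragraph{Proof of Lemma}
\emph{The case $r=1$.}
Here $A_Y=Y\otimes\Lambda$. The functor $Y\mapsto A_Y$ is exact, so it has a right adjoint $\Theta$ from $(\Lambda,\Lambda)$-bimodules to $\B$. For a bimodule $F$ let $|F|$ refer to the underlying left module. Forgetting the right action gives an injection
$$\Hom(Y,\Theta F)=\Hom_{\Lambda,\Lambda}(A_Y,F)\subseteq\Hom_\B(Y\otimes\Lambda,F)=\Hom(Y,F\otimes\Lambda^*),$$
natural in $Y$. So $\Theta F$ embeds in $F\otimes\Lambda^*$, and $|\Theta F|\le d|F|$.

Put $K_0=T$. Inductively put $U_j=\Theta K_j$ and $\Phi_j=A_{U_j}$, and let $K_{j+1}$ be the kernel of the counit $\Phi_j\to K_j$. Then $|U_j|\le d|K_j|$ and $|K_{j+1}|\le d|U_j|$, so that $|U_j|\le d^{2j+1}$.
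The functor $\Theta$ is left exact and turns a counit into a split epimorphism. So the sequences
$$0\to\Theta K_{j+1}\to\Theta\Phi_j\to\Theta K_j\to0$$
are split exact. Thus the $\Phi_j$ form a complex for which $\Theta\Phi_\bullet\to\Theta T$ is a homotopy equivalence.

\emph{The case of trivial $G$.}
Given $(\Lambda,\Lambda)$-bimodules $F_1,\dots,F_r$, let $\langle F_1,\dots,F_r\rangle$ be the $(\Lambda,\Gamma)$-bimodule that belongs to the functor $F_1(X_1)\otimes\cdots\otimes F_r(X_r)$. We claim that
\begin{equation}\label{kunneth}
\Hom_{\Lambda,\Gamma}(A_Y,\langle F_1,\dots,F_r\rangle)\cong\Hom_\B(Y,\Theta F_1\otimes\cdots\otimes\Theta F_r),
\end{equation}
naturally in all the $F_i$. Indeed, for objects $U$, $V$ and a bimodule $F$, duality gives
$$\Nat_X(U\otimes X,V\otimes F(X))\cong\Hom(V^*\otimes U,\Theta F)\cong\Hom(U,V\otimes\Theta F),$$
naturally in $U$, $V$, $F$. Apply this with $F=F_r$, $U=Y\otimes X_1\otimes\cdots\otimes X_{r-1}$ and $V=F_1(X_1)\otimes\cdots\otimes F_{r-1}(X_{r-1})$. This removes the variable $X_r$. Use the braiding to move $\Theta F_r$ to the front, and remove $X_{r-1}$ in the same way. After $r$ such steps we have (\ref{kunneth}).

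Now $\langle T,\dots,T\rangle=T$, and the total complex of $\langle\Phi_\bullet,\dots,\Phi_\bullet\rangle$ is augmented over it. The augmented complex is relatively exact by (\ref{kunneth}), since $(\Theta\Phi_\bullet)^{\otimes r}\to(\Theta T)^{\otimes r}$ is a homotopy equivalence. By the braiding, the term in degree $j$ is isomorphic to $A_{V_j}$, where
$$V_j=\bigoplus_{j_1+\cdots+j_r=j}U_{j_1}\otimes\cdots\otimes U_{j_r},\qquad |V_j|\le2^{r+j}d^{2j+r}.$$

\emph{The general case.}
For a nontrivial finite Coxeter group with $s$ Coxeter generators, De Concini and Salvetti \cite{DS} construct a resolution of the trivial module that is free of rank $\binom{s+i-1}{i}$ in degree $i$. A Young subgroup is such a group with $s<r$, or it is trivial. So $k$ has a resolution $L_\bullet$ by free right $kG$-modules with $\rk L_i\le2^{r+i}$.

Let $\Lambda$ and $\Gamma$ act on $L_i$ through $\varepsilon$. Then $L_\bullet\to T\to0$ is a complex of $(\Lambda,\Gamma G)$-bimodules. It is contractible over $(\Lambda,\Gamma)$, hence relatively exact. Each $L_i$ is a sum of at most $2^{r+i}$ copies of $T\otimes_\Gamma\Gamma G$. By Lemma~\ref{standard} and the previous case, $T\otimes_\Gamma\Gamma G$ has a standard resolution with terms $A^G_{V_j}$. Wall's lemma now gives a standard resolution of $T$ with
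$$|Y_j|\le\sum_{i=0}^j2^{r+i}\,|V_{j-i}|\le(j+1)\,2^{2r+j}d^{2j+r}\le(4d^2)^{r+j}.$$
\qed

The last lemma is linear algebra. A contravariant functor $h$ from an abelian category to finite dimensional vector spaces is \emph{half exact} if $h(M'')\to h(M)\to h(M')$ is exact for every short exact sequence $0\to M'\to M\to M''\to0$.

\begin{lemma}\label{ghost}
Let $h_c\to h_{c-1}\to\cdots\to h_0$ be natural transformations of half exact functors. Write $\rho_{a,b}(M)$ for the rank of $h_a(M)\to h_b(M)$. If $M=M^0\supseteq M^1\supseteq\cdots\supseteq M^c=0$, then
$$\rho_{c,0}(M)\le\sum_{q=0}^{c-1}\rho_{q+1,q}(M^q/M^{q+1}).$$
\end{lemma}

\paragraph{Proof of Lemma}
By induction it is enough to show that $\rho_{c,0}(M)\le\rho_{c,1}(M^1)+\rho_{1,0}(M/M^1)$.
The kernel $U$ of $h_c(M)\to h_1(M^1)$ has codimension at most $\rho_{c,1}(M^1)$. The image of $U$ in $h_1(M)$ comes from $h_1(M/M^1)$. So the image of $U$ in $h_0(M)$ has dimension at most $\rho_{1,0}(M/M^1)$.
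\qed

\paragraph{Proof of Theorem~\ref{key}.}
Write $\Sigma=\Sigma_r$ and $c=rd$, so that $t>c$. Fix a standard resolution $\Psi_\bullet$ of the $(\Lambda,\Gamma\Sigma)$-bimodule $T$. Let $\Psi_{\le q}$ be the subcomplex $\Psi_q\to\cdots\to\Psi_0$. For a bounded complex $M$ of $\Gamma\Sigma$-modules put
$$h^m_q(M)=\Ext^m_\B(\Psi_{\le q}(M),W),$$
where $\Psi_{\le q}(M)$ means the total complex. By Lemma~\ref{standard}(1) these functors invert quasi-isomorphisms and turn short exact sequences into long exact sequences. The inclusions $\Psi_{\le q}\subseteq\Psi_{\le q+1}$ give natural maps $h^m_{q+1}\to h^m_q$.

Put $Z=\Omega^n\one$ and $E=\one^{\boxtimes r}$. Both $Z^{\boxtimes r}$ and $E$ are $\Gamma\Sigma$-modules. We shall estimate the rank $\rho$ of
$$h_c^t(Z^{\boxtimes r})\to h_0^t(Z^{\boxtimes r})$$
from below and from above.

\emph{The lower bound.}
The tensor product of the natural surjections $X_i\to X_i/(\ker\varepsilon)X_i$ is a map $A_\one\to T$. It induces a map $A_\one^\Sigma\to T$, whose value on $E$ is an isomorphism $\one\to\one$. By relative exactness it lifts to $\Psi_0$. So the identity of $\one$ factors as
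$$\one\to\Psi_{\le0}(E)\to\Psi_{\le c}(E)\to T(E)=\one .$$
Hence, for every $m$, the rank of $h_c^m(E)\to h_0^m(E)$ is at least $\dim\Ext^m(\one,W)$.

Let $X$ be the truncated minimal resolution $Z\to P_{n-1}\to\cdots\to P_0$ of $\one$, with $Z$ in degree $n$. With the usual signs, $X^{\boxtimes r}$ is a complex of $\Gamma\Sigma$-modules, and $X^{\boxtimes r}\to E$ is a quasi-isomorphism. The top term of $X^{\boxtimes r}$ is $Z^{\boxtimes r}$, in degree $nr$. No sign enters the action of $\Sigma$ on it, because $n$ is even. Let $Q$ be the subcomplex formed by the other terms, so that we have an exact sequence
$$0\to Q\to X^{\boxtimes r}\to Z^{\boxtimes r}[nr]\to0 .$$
Over $\Gamma$, each term of $Q$ is a sum of external products with at least one projective factor. Therefore $\Psi_{\le q}(Q)$ is a complex of projective objects of $\B$, concentrated in degrees less than $nr+q$. Thus $h_q^m(Q)=0$ for $m\ge nr+q$. As $t>c$, we get isomorphisms
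$$h_q^t(Z^{\boxtimes r})\cong h_q^{nr+t}(E)\qquad(0\le q\le c),$$
compatible with change of $q$. We conclude that
\begin{equation}\label{lower}
\dim\Ext^{nr+t}(\one,W)\le\rho .
\end{equation}

\emph{The upper bound.}
Let $Z=Z^0\supseteq Z^1\supseteq\cdots\supseteq Z^d=0$ be the radical series. Write $\gr Z=S_1\oplus\cdots\oplus S_N$, where each $S_i$ is a simple summand of one of the layers. Put
$$M^q=\sum_{a_1+\cdots+a_r\ge q}Z^{a_1}\boxtimes\cdots\boxtimes Z^{a_r}.$$
These are $\Gamma\Sigma$-submodules, with $M^0=Z^{\boxtimes r}$ and $M^c=0$. The associated graded module is $(\gr Z)^{\boxtimes r}$. It is the direct sum of the homogeneous submodules
$$M_\alpha=\Gamma\Sigma\otimes_{\Gamma G_\alpha}S_\alpha,$$
where $\alpha=(\alpha_1,\dots,\alpha_N)$ runs over the sequences of nonnegative integers with sum $r$, and
$$G_\alpha=\Sigma_{\alpha_1}\times\cdots\times\Sigma_{\alpha_N},\qquad S_\alpha=S_1^{\boxtimes\alpha_1}\boxtimes\cdots\boxtimes S_N^{\boxtimes\alpha_N}.$$
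There are $\binom{N+r-1}{r}$ such sequences. In view of (\ref{lower}) and Lemma~\ref{ghost}, the theorem follows from this claim:
\begin{quote}
For every $\alpha$ and every $q<c$, the map $h^t_{q+1}(M_\alpha)\to h^t_q(M_\alpha)$ has rank at most $(32d^6)^t$.
\end{quote}

To prove the claim, restrict $\Psi_\bullet$ to $G=G_\alpha$. Then $\Psi_{\le q}(M_\alpha)=\Psi_{\le q}\otimes_{\Gamma G}S_\alpha$, and by Lemma~\ref{standard}(2) the restriction is a standard resolution of $T$. Let $\Psi'_\bullet$ be the standard resolution that Lemma~\ref{small} provides for $G$. By comparison there are chain maps $f:\Psi_\bullet\to\Psi'_\bullet$ and $g:\Psi'_\bullet\to\Psi_\bullet$ of $(\Lambda,\Gamma G)$-bimodules with $gf$ homotopic to the identity. The homotopy sends $\Psi_{\le q}$ into $\Psi_{\le q+1}$. So the inclusion of $\Psi_{\le q}$ into $\Psi_{\le q+1}$ is homotopic to the composite
$$\Psi_{\le q}\xrightarrow{\ f\ }\Psi'_{\le q}\xrightarrow{\ g\ }\Psi_{\le q+1}.$$
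The map in the claim therefore factors through $\Ext^t(\Psi'_{\le q}(S_\alpha),W)$.

The term of $\Psi'_{\le q}(S_\alpha)$ in degree $j$ is $Y_j\otimes S_1^{\otimes\alpha_1}\otimes\cdots\otimes S_N^{\otimes\alpha_N}$. Its Frobenius--Perron dimension is at most $(4d^2)^{r+j}d^r$. Using (\ref{trivial}) and the inequalities $r<t$ and $q<t$, we find
$$\dim\Ext^t(\Psi'_{\le q}(S_\alpha),W)\le\sum_{j=0}^q(4d^2)^{r+j}\,d^r\,d^{t-j}\le t\,(4d^2)^{2t}d^{2t}\le(32d^6)^t .$$
This proves the claim and the theorem.
\qed

\begin{remark}
Subexponential growth passes to every finite exact module category $\mathcal M$ over $\C$. Let $P_\bullet$ be the resolution of $\one$ from the proof of Theorem~\ref{main}. For $M\in\mathcal M$ the complex $P_\bullet\otimes M$ is a projective resolution of $M$, by the definition of an exact module category. The length of $P_m\otimes M$ is at most $|P_m|$ times the largest length of $S\otimes M$, with $S$ simple in $\C$.
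\end{remark}

\end{document}
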